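\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=8em]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\Eb}{\overline{E}}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\inv}{inv}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

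\title{The stability slope of Cohen--Lenstra Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Hurwitz spaces governing the Cohen--Lenstra moments of $5$-groups have rational homological stability of slope $\frac35$, and that this slope is optimal. For $\ell$-groups with $\ell\geqslant7$ we prove stability of slope $\frac23$ and rule out every slope above $1-\frac2\ell$. The stable ranges come from reducing the stability Hopf algebra modulo $\ell$, and the unstable classes are detected on the coinvariant algebra of a dihedral group. As a consequence, for $q$ above an explicit bound, the $5$-group moments of class groups over $\F_q(t)$ converge with error $O(X^{-3/10+\varepsilon})$, which is the exponent predicted by Hough for $5$-torsion.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

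Let $\ell\geqslant5$ be a prime, and let $G$ be a group of order $2\ell^a$, $a\geqslant1$, which is generated by its set $c$ of involutions. Write $\Hur_n$ for the Hurwitz space of pointed $G$-covers of the plane with $n$ branch points and local monodromy in $c$, and $\CHur_n$ for the subspace of connected covers. When $G=H\rtimes\Z/2$ is generalised dihedral, these spaces govern the $H$-moment in the Cohen--Lenstra heuristics over $\F_q(t)$.

Ellenberg--Venkatesh--Westerland \cite[Theorem 6.1]{EVW16} proved that $H_i(\Hur_n;\Q)$ stabilises in a range $i<sn-\text{(constant)}$, for some slope $s>0$ depending on $G$. Landesman--Levy \cite{LL24} showed that, stably, each component has the rational homology of the configuration space $\Conf_n$. In particular the stable groups vanish for $i\geqslant2$. It has remained open what the best possible slope is. We determine it when $\ell=5$, and confine it to the interval $[\frac23,1-\frac2\ell]$ otherwise. Throughout we put
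\[
\mu=\min(\ell,6),\qquad\text{so that}\qquad
1-\tfrac2\mu=\begin{cases}\frac35,&\ell=5,\\[2pt] \frac23,&\ell\geqslant7.\end{cases}
\]

\begin{thm}[\S\ref{sec: range}]\label{thm: stab}
There is a constant $\kappa$, depending on $G$, such that for every component $Z$ of $\Hur_n$ the map $H_i(Z;\Q)\to H_i(\Conf_n;\Q)$ is an isomorphism whenever $i<(1-\frac2\mu)n-\kappa$.
\end{thm}

\begin{thm}[\S\ref{sec: classes}]\label{thm: classes}
For every sufficiently large $k$ there is a non-zero group $H_i(\CHur_n;\Q)$ with
\[
\mu k-O(1)\leqslant n\leqslant\ell k\qquad\text{and}\qquad i=n-2k+O(1),
\]
where the implied constants do not depend on $k$.
\end{thm}

The groups in Theorem \ref{thm: classes} have $i\to\infty$ and $i\leqslant(1-\frac2\ell)n+O(1)$, so no slope above $1-\frac2\ell$ is possible. For $\ell=5$ they lie at bounded distance from $(n,i)=(5k,3k)$, and \emph{the optimal slope is exactly $\frac35$, for every $G$}. For $\ell\geqslant7$ we are not able to close the gap between the two theorems; Remark \ref{rem: gap} locates the difficulty.

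The best earlier slopes known to us are those of Ma \cite{Ma26}, who showed how to extrapolate a stable range from finitely many homology groups. For an abelian group $H$ of rank $r$ he obtains the slope $\frac1{2r+3}$, and by machine computation he improves this for some small groups, for example to $\frac12$ for $\Z/7$. His results allow any odd $|H|$, whereas our method needs a prime power.

The arithmetic interest of the slope is that it controls the error term in the Cohen--Lenstra moments. For odd $n$, let $\mathfrak S_n$ be the set of quadratic extensions $\F_q(t)(\sqrt f)$ with $f$ squarefree of degree $n$.

\begin{thm}[\S\ref{sec: arithmetic}]\label{thm: moments}
Let $H$ be a non-trivial finite abelian $\ell$-group, and let $q>|H|^2$ be an odd prime power with $\ell\nmid q(q-1)$. Put $X=q^n$ and $\delta=\max(\frac1\mu,\log_q|H|)$. Then for odd $n$ and every $\varepsilon>0$,
\[
\frac1{|\mathfrak S_n|}\sum_{L\in\mathfrak S_n}|\Sur(\Cl_L,H)|=1+O_{H,q,\varepsilon}\big(X^{-\frac12+\delta+\varepsilon}\big).
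\]
In particular, for $q\geqslant|H|^\mu$ the error is $O(X^{-3/10+\varepsilon})$ if $\ell=5$, and $O(X^{-1/3+\varepsilon})$ if $\ell\geqslant7$.
\end{thm}

The main term, for $q$ sufficiently large, is due to \cite{LL24}. Again for large $q$, \cite{Ma26} gives the exponent $-\frac1{4r+6}$, and $-\frac14$ for $\Z/7$. Hough \cite{Hou19} conjectured that the average number of ideal classes of order $\ell$ in imaginary quadratic number fields has a secondary term of size $X^{-1/2+1/\ell}$. For $\ell=5$, Theorem \ref{thm: moments} is an upper bound with this exponent in the function field setting. We do not prove that a secondary term is present.

Our approach is modelled on Wang's proof that the slope $\frac23$ for $H_*(\GL_n(\F_2);\F_2)$ is sharp \cite{Wan26}. Wang works with the stability Hopf algebra of Randal-Williams \cite{RW25}, finds a copy of the finite algebra $A(1)$ in its dual, and uses the periodic cohomology of $A(1)$ to detect classes in the cofibre of stabilisation. For Hurwitz spaces the dual of the stability Hopf algebra is the quantum shuffle algebra $\A$ of Ellenberg--Tran--Westerland \cite{ETW17}. Our detector is the subalgebra
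\[
\CC[\theta_+,\theta_-]/(\theta_+\theta_-,\ \theta_+^\ell-\theta_-^\ell),
\]
whose relation of degree $\ell$ produces the slope $1-\frac2\ell$. This embedding of a coinvariant algebra is the dihedral case of a theorem of Bazlov \cite{Baz06}, extending work of Fomin--Kirillov \cite{FK99}. For $G=S_3$, a related periodic class was found by \c{S}tefan--Vay \cite{SV16} and connected with the secondary term for cubic fields by Chang \cite{Cha23}.

For the stable range we use the same algebra over $\F_\ell$. There the conjugation action of $G$ becomes triangular, and $\A$ can be built by adjoining powers of Lyndon words one at a time. Such bases go back to Radford \cite{Rad79} and Kharchenko \cite{Kha99}, and were developed for triangular braidings by Ufer \cite{Ufe04}. The idea of simplifying these braidings by reduction modulo $\ell$ appears in the work of Heckenberger--Meir--Vendramin \cite{HMV24} on finite-dimensional Nichols algebras. What we add is control of the stabilisation cofibre along the resulting chain of subalgebras. The slope exceeds $\frac12$ because of a sign: only Lyndon words of odd length are truncated at their square.

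\subsection{Outline}
In \S\ref{sec: background} we recall the algebra $\A$ and two facts about Lyndon words. In \S\ref{sec: tools} we isolate a class of subalgebras of $\A$ and construct the stabilisation cofibre over them. \S\ref{sec: mod l} contains the main estimate, and \S\ref{sec: detector} constructs the detector. These are put to use in \S\ref{sec: applications}, where Theorems \ref{thm: stab} and \ref{thm: classes} are proved. Class groups are treated in \S\ref{sec: arithmetic}.

\section{Background}\label{sec: background}

\subsection{Hurwitz spaces}
Put $N=|c|$. The standard generators of the braid group act on $c^n$ by replacing adjacent entries $(g,h)$ by $(h,hgh)$. The associated finite covering is $\Hur_n\to\Conf_n$, and $\CHur_n$ corresponds to the tuples that generate $G$.

The Sylow $\ell$-subgroup of $G$ has index two. Hence for $g,h\in c$ the product $gh$ has odd order, and $g$ is conjugate to $h$ in $\langle g,h\rangle$. Thus $(G,c)$ is non-splitting in the sense of \cite{EVW16}, and the following applies.

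\begin{thm}[{\cite[\S1.4]{LL24}}]\label{thm: LL}
There are constants $I,J$ such that, for $n>Ii+J$ and every component $Z\subset\Hur_n$, the map $H_i(Z;\Q)\to H_i(\Conf_n;\Q)$ is an isomorphism.
\end{thm}

Recall that $\Conf_n$ has the rational homology of a circle for $n\geqslant2$.

\subsection{The stability Hopf algebra}
Let $\kk$ be a field. Let $\Delta$ be the tensor algebra over $\kk$ on the set $c$, made into a braided Hopf algebra with primitive generators using the braiding $g\otimes h\mapsto-h\otimes hgh$. We work with its graded dual $\A$, and call the grading \emph{weight}.

Explicitly, $\A_n$ is the space of functions $c^n\to\kk$. An \emph{inversion} of a subset $S\subset\{1,\dots,n\}$ is a pair $j<i$ with $j\notin S$ and $i\in S$. For $\mathbf g\in c^n$, let $\mathbf g_S$ be the subtuple indexed by $S$. Let $\mathbf g^S$ be the complementary subtuple, in which each $g_j$ has been conjugated by the $g_i$ with $j<i\in S$, in increasing order of $i$. The product of $F\in\A_m$ and $F'\in\A_{n-m}$ is
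\begin{equation}\label{eq: product}
(F*F')(\mathbf g)=\sum_{|S|=m}(-1)^{\inv(S)}F(\mathbf g_S)\,F'(\mathbf g^S).
\end{equation}

Let $C\subset\A$ be a graded subalgebra with augmentation ideal $C_+$. Modules are graded left modules, $M\langle m\rangle$ is $M$ with weights raised by $m$, and $\Ext^{j,n}$ consists of the classes of cohomological degree $j$ that lower weight by $n$. We write
\[
E^{j,n}(C)=\Ext_C^{j,n}(\kk,\kk).
\]
This is the cohomology of the cobar complex $\Omega(C)$, which is the tensor algebra on $C_+^\vee$. Its differential is the graded derivation given on generators by the reduced coproduct, $d[w]=\sum[w'|w'']$. Concatenation gives the Yoneda product, up to conventions on order and sign which will not matter.

\begin{thm}[{\cite[Theorem 1.3 and \S4]{ETW17}}]\label{thm: ETW}
Over any field there are isomorphisms $H_i(\Hur_n;\kk)\cong E^{n-i,n}(\A)$, compatible with products.
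\end{thm}

So the homology of Hurwitz spaces is the cohomology of the coalgebra $\Delta$. This is the sense in which $\Delta$ plays the part of the stability Hopf algebra; we will not need the general theory of \cite{RW25}.

\subsection{Lyndon words}\label{sec: lyndon}
Order the words in a finite ordered alphabet lexicographically, with a proper prefix counting as smaller. A non-empty word is \emph{Lyndon} if it is smaller than each of its proper non-empty suffixes. Every word is uniquely a non-increasing concatenation of Lyndon words.

Let $v\odot w$ be the word obtained by arranging all the Lyndon factors of $v$ and $w$ in non-increasing order. Let $\sh_S(v,w)$ be the shuffle with $v$ in the positions $S$ and $w$ in the others. For fixed $S$, it is strictly increasing in each of $v$ and $w$.

\begin{lem}\label{lem: lyndon}
\leavevmode
\begin{enumerate}[(i)]
\item Let $\lambda$ be Lyndon and $e\geqslant1$. Then $w<\lambda^e$ if and only if $w=\lambda^aw'$, with $a<e$ and all Lyndon factors of $w'$ smaller than $\lambda$.
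\item The largest shuffle of $v$ and $w$ is $v\odot w$. It arises only from those $S$ which interleave whole Lyndon factors in non-increasing order.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $w<\lambda$, then the first and largest Lyndon factor of $w$ is smaller than $\lambda$. For the converse, by induction it suffices to show that $w_1,w_2<\lambda$ implies $w_1w_2<\lambda$, for $w_1$ non-empty. This is clear unless $\lambda=w_1\lambda'$, and in that case it follows from $w_2<\lambda<\lambda'$. This proves the case $e=1$. In general write $w=\lambda^aw'$ where $\lambda$ is not a prefix of $w'$. Then $w<\lambda^e$ if and only if $a<e$ and $w'<\lambda$.

(ii) We use Radford's theorem (\cite{Rad79}, \cite[Theorem 6.1]{Reu93}): if $\lambda$ occurs $a_\lambda$ times as a Lyndon factor of $v$, then the ordinary shuffle product over $\Z$ of all the factors is $(\prod a_\lambda!)\,v$ plus smaller words. Let $b_\lambda$ be the multiplicities for $w$, and apply the theorem to $v$, $w$ and $v\odot w$. By monotonicity of $\sh_S$, the largest shuffle of $v$ and $w$ is $v\odot w$, and it arises from exactly $\prod\binom{a_\lambda+b_\lambda}{a_\lambda}$ subsets $S$. The interleavings of whole factors already account for this number.
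\end{proof}

\section{Tools for working with subalgebras}\label{sec: tools}

The detector and the subalgebras of \S\ref{sec: mod l} share a closure property, whose consequences we collect here. For $g\in c$ and $F\in\A_n$, define
\[
(\partial_gF)(g_1,\dots,g_{n-1})=F(g_1,\dots,g_{n-1},g),\qquad
(\alpha_gF)(g_1,\dots,g_n)=(-1)^nF(gg_1g,\dots,gg_ng),
\]
with $\partial_g1=0$. Then $\alpha_g$ is an algebra involution. Splitting the sum \eqref{eq: product} according to whether $n\in S$ gives the usual braided Leibniz rule
\begin{equation}\label{eq: leibniz}
\partial_g(F*F')=F*\partial_gF'+\partial_gF*\alpha_gF'.
\end{equation}

\begin{defn}
A graded subalgebra $C\subset\A$ is \emph{admissible} if it is preserved by all the $\partial_g$ and $\alpha_g$. We write $[g]\in E^{1,1}(C)$ for evaluation at $g$, and put $u_g=[g]^2$.
\end{defn}

\begin{prop}\label{prop: admissible}
Let $C$ be admissible.
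\begin{enumerate}[(i)]
\item $\A$ is free as a right $C$-module.
\item For $x\in E^{j,*}(C)$ we have $x[g]=(-1)^j[g]\,\alpha_g(x)$. In particular $u_g$ is central in $E(C)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Choose homogeneous $b_i$ lifting a basis of $\A/\A C_+$. They generate $\A$ over $C$, by induction on weight. Suppose $\sum b_i*c_i=0$ is a non-trivial homogeneous relation, and let $m$ be the least weight of a non-zero $c_i$. Apply $\partial=\partial_{g_1}\cdots\partial_{g_m}$. By \eqref{eq: leibniz} and admissibility, $\partial(b_i*c_i)\equiv b_i*\partial c_i$ modulo $\A C_+$. Hence $\sum c_i(g_1,\dots,g_m)\,b_i\equiv0$, the sum being over those $c_i$ of weight $m$. As the $g_j$ are arbitrary, these $c_i$ all vanish, a contradiction.

(ii) Let $\eta$ and $\alpha$ be the transposes of $\partial_g$ and $\alpha_g$ on $C_+^\vee$. Extend $\alpha$ multiplicatively to $\Omega(C)$, and extend $\eta$ by $\eta(xy)=x\,\eta(y)+\eta(x)\,\alpha(y)$. We claim that for a cochain $x$ of degree $j$,
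\[
(d\eta-\eta d)(x)=[g]\,\alpha(x)-(-1)^jx\,[g].
\]
For $j=1$ this is the transpose of \eqref{eq: leibniz}. Both sides are operators $T$ satisfying $T(xy)=T(x)\alpha(y)+(-1)^jxT(y)$, so the claim holds in general. Passing to cohomology gives the formula, and applying it twice shows that $u_g$ is central.
\end{proof}

\subsection{The stabilisation cofibre}
The ring of components $R=\bigoplus_nH_0(\Hur_n;\kk)=\bigoplus_nE^{n,n}(\A)$ is generated by the $[g]$. By Proposition \ref{prop: admissible}(ii), they satisfy
\begin{equation}\label{eq: relations}
[h][g]=[g][ghg],\qquad u_h[g]=u_{ghg}[g].
\end{equation}
We need a stabilisation class which remains effective in characteristic $\ell$. For each non-empty $S\subset c$, choose a monomial $m_S$ of degree $N$ in the $u_g$ involving exactly those $u_g$ with $g\in S$. Put
\[
U=\sum_{\varnothing\neq S\subset c}(-1)^{|S|-1}m_S\ \in R_{2N}.
\]

\begin{lem}\label{lem: U}
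Over any field, $R/UR$ is finite-dimensional.
\end{lem}

\begin{proof}
Let $R'$ be the central subalgebra generated by the $u_g$. A monomial in the $[g]$ of length greater than $N$ has a repeated letter, and by \eqref{eq: relations} it is then divisible by some $u_g$. So $R$ is a finite $R'$-module. By the Nullstellensatz, it suffices to show that $\phi(U)\neq0$ for every homomorphism $\phi\colon R'\to\overline\kk$ for which $c'=\{g\mid\phi(u_g)\neq0\}$ is non-empty.

By \eqref{eq: relations} we have $u_hu_g=u_{ghg}u_g$, so the function $h\mapsto\phi(u_h)$ is invariant under conjugation by elements of $c'$. Any two elements of $c'$ are conjugate in the subgroup they generate. Thus the function takes a single value $z\neq0$ on $c'$, and
\[
\phi(U)=z^N\sum_{\varnothing\neq S\subset c'}(-1)^{|S|-1}=z^N.\qedhere
\]
\end{proof}

Let $K$ be the cone of $U\colon\kk\langle-2N\rangle[-2N]\to\kk$ in the derived category of $\A$-modules. For a graded subalgebra $C$ put
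\[
\Eb^{j,n}(C)=\Ext_C^{j,n}(\kk,K),\qquad P_C(z,t)=\sum_{j,n}\dim\Eb^{j,n}(C)\,z^jt^n.
\]
There is a long exact sequence of $E(C)$-modules
\begin{equation}\label{eq: les}
\cdots\to E^{j-2N,n-2N}(C)\xrightarrow{U}E^{j,n}(C)\to\Eb^{j,n}(C)\to E^{j+1-2N,n-2N}(C)\xrightarrow{U}\cdots.
\end{equation}
For $C=\A$, Theorem \ref{thm: ETW} turns it into
\begin{equation}\label{eq: les hur}
\cdots\to H_i(\Hur_{n-2N})\xrightarrow{U}H_i(\Hur_n)\to\Eb^{n-i,n}(\A)\to H_{i-1}(\Hur_{n-2N})\xrightarrow{U}\cdots.
\end{equation}

\begin{prop}\label{prop: nilpotence}
There is an integer $\nu$ such that $\xi^\nu$ annihilates $\Eb(C)$, for every admissible $C$ and every $\xi\in E^{1,1}(C)$.
\end{prop}

\begin{proof}
Since $U$ is central in $E(C)$, it annihilates its own kernel and cokernel. So $U^2$ annihilates $\Eb(C)$ by \eqref{eq: les}. By Lemma \ref{lem: U} there is a $\nu$ with $R_\nu\subset U^2R$. Finally, $\xi$ is a linear form on $C_1$, so it is the restriction of an element of $R_1=\A_1^\vee$.
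\end{proof}

\section{The stability Hopf algebra modulo $\ell$}\label{sec: mod l}

This section is devoted to the following estimate. The symbol $\preceq$ denotes coefficientwise inequality of power series.

\begin{thm}\label{thm: series}
Let $\kk$ be $\F_\ell$ or a field of characteristic zero. Then
\[
P_\A(z,t)\preceq Q(z,t)\prod_{y\in Y'}\frac{1+zt^{|y|}}{1-z^2t^{r(y)|y|}},
\]
where $Q$ is a polynomial with non-negative coefficients, $Y'$ is a set of non-empty words in $N$ letters, $|y|$ is the length of $y$, and the $r(y)\geqslant2$ are integers with $r(y)|y|\geqslant\mu$.
\end{thm}

Until the last paragraph of the proof we take $\kk=\F_\ell$.

\subsection{Leading words}
A normal $\ell$-subgroup acts trivially on every simple $\F_\ell G$-module, so the simple modules are the trivial and sign representations. Hence $\A_1$ has an ordered basis $f_1<\dots<f_N$, and there are signs $\epsilon(f_j)$, such that for all $g\in c$
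\begin{equation}\label{eq: triangular}
\big(h\mapsto f_j(ghg)\big)\in\epsilon(f_j)f_j+\operatorname{span}(f_1,\dots,f_{j-1}).
\end{equation}
We identify a word $f_{j_1}\cdots f_{j_n}$ with the function $\prod_kf_{j_k}(g_k)$. The words form a basis of $\A$. Juxtaposition and ordinary powers of words will mean concatenation, while $y^{*b}$ is a power in $\A$. The \emph{leading word} of a non-zero homogeneous element is the largest word occurring in it.

\begin{lem}\label{lem: triangular}
For words $v,w$, the term of $v*w$ indexed by $S$ in \eqref{eq: product} is $\pm\sh_S(v,w)$ plus a combination of smaller words. The sign is the product, over the inversions $j<i$ of $S$, of $-\epsilon(f)$, where $f$ is the letter in position $j$.
\end{lem}

\begin{proof}
A letter $f$ in a position $j\in S$ contributes the factor $f(g_j)$. Suppose instead that $j\notin S$ and that $j$ takes part in $m$ inversions. By \eqref{eq: triangular} the letter contributes
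\[
\epsilon(f)^mf(g_j)+\sum_{f'<f}f'(g_j)\,\varphi_{f'}(g_{j+1},\dots,g_n)
\]
for some functions $\varphi_{f'}$. Multiply out. Taking the first summand everywhere gives the stated main term. In any other term, consider the leftmost position at which another summand is taken. The letter there has decreased, and the letters to its left are unchanged, because the functions $\varphi_{f'}$ involve only later variables.
\end{proof}

By Lemma \ref{lem: lyndon}(ii), it follows that every word in $v*w$ is at most $v\odot w$. When one copy of a Lyndon word $\lambda$ passes another, Lemma \ref{lem: triangular} gives the sign
\[
\chi_\lambda=\Big(\prod_f(-\epsilon(f))\Big)^{|\lambda|},
\]
where $f$ runs over the letters of $\lambda$ with multiplicity. In particular,
\begin{equation}\label{eq: parity}
\chi_\lambda=1\quad\text{whenever $|\lambda|$ is even.}
\end{equation}

\begin{defn}
Let $Y$ be the set of words $y=\lambda^e$ with $\lambda$ Lyndon and
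\[
e\in\{1,\ell,\ell^2,\dots\}\ \text{ if }\chi_\lambda=1,\qquad
e\in\{1,2,2\ell,2\ell^2,\dots\}\ \text{ if }\chi_\lambda=-1.
\]
The \emph{height} $r(y)$ is $2$ if $\chi_\lambda=-1$ and $e=1$, and is $\ell$ otherwise. Thus $y^{r(y)}$ is the next power of $\lambda$ in $Y$. We call $y$ \emph{exceptional} if it is a single letter of height $2$, and let $Y'\subset Y$ consist of the non-exceptional words.
\end{defn}

By \eqref{eq: parity}, an element of $Y'$ of height $2$ has length at least $3$. So $r(y)|y|\geqslant\mu$ for all $y\in Y'$, as Theorem \ref{thm: series} requires.

\begin{lem}\label{lem: leading}
Let $y\in Y$ have height $r$, and let $F$ be homogeneous with leading word $w$. If $w<y^{r-1}$, then $y*F$ and $F*y$ both have leading word $yw$. If $w=y^{r-1}$, then all words in $y*F$ are smaller than $y^r$.
\end{lem}

\begin{proof}
Write $y=\lambda^e$ and $w=\lambda^aw'$ with $w'<\lambda$, so that $y\odot w=yw$. By monotonicity of shuffles, the smaller words of $F$ contribute only words smaller than $yw$, so we may take $F=w$. By Lemmas \ref{lem: lyndon}(ii) and \ref{lem: triangular}, the coefficient of $yw$ in either product is, up to sign, the Gaussian binomial coefficient $\binom{e+a}{e}_{\chi_\lambda}$.

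If $r=2$, this is $1$ for $a=0$ and $0$ for $a=1$. If $r=\ell$, it is $1+\lfloor a/e\rfloor$ modulo $\ell$, by Lucas' theorem and the identity $\binom{m}{2b}_{-1}=\binom{\lfloor m/2\rfloor}{b}$. In both cases it is non-zero for $a<e(r-1)$ and zero for $a=e(r-1)$.
\end{proof}

\subsection{A chain of subalgebras}
For a non-empty word $v$, let $C(v)\subset\A$ be the span of all words smaller than $v$.

\begin{prop}\label{prop: chain}
For every $y\in Y$, the subspace $C(y)$ is an admissible subalgebra. Moreover, for $1\leqslant a\leqslant r(y)$,
\begin{equation}\label{eq: free}
C(y^a)=\bigoplus_{b<a}y^{*b}*C(y)=\bigoplus_{b<a}C(y)*y^{*b},
\end{equation}
and this is free over $C(y)$ on either side, with basis the $y^{*b}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem: lyndon}(i), the words smaller than $y^a$ are the $y^bw$ with $b<a$ and $w<y$. By Lemma \ref{lem: leading}, both $y^{*b}*w$ and $w*y^{*b}$ have leading word $y^bw$. So each of these two families is a vector space basis of $C(y^a)$. This gives \eqref{eq: free}, and gives freeness once $C(y)$ is known to be a subalgebra.

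Fix a Lyndon word $\lambda$. If $v,w<\lambda$, then $v\odot w<\lambda$ by Lemma \ref{lem: lyndon}(i), so $C(\lambda)$ is a subalgebra. Suppose inductively that $C(y)$ is a subalgebra, where $y=\lambda^e\in Y$ has height $r$. By \eqref{eq: free}, $C(y^r)$ is a $C(y)$-bimodule. It contains $y^{*r}$ by Lemma \ref{lem: leading}, so it is also stable under left multiplication by $y$. By \eqref{eq: free} again, it is a subalgebra.

Finally, $\partial_g$ sends a word to a multiple of a prefix, and $\alpha_g$ sends a word $w$ to $\pm w$ plus smaller words. So both preserve $C(y)$.
\end{proof}

\begin{prop}\label{prop: step}
Let $y\in Y$ have length $m$ and height $r$, and put $C'=C(y)$ and $C''=C(y^r)$. Then
\[
P_{C''}\preceq\frac{1+zt^m}{1-z^2t^{rm}}\,P_{C'}.
\]
If $y$ is exceptional, then also $P_{C''}\preceq\big(1+zt+\dots+(zt)^{\nu-1}\big)P_{C'}$, with $\nu$ as in Proposition \ref{prop: nilpotence}.
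\end{prop}

\begin{proof}
Let $M=C''\otimes_{C'}\kk=C''/C''C'_+$. By Proposition \ref{prop: chain} it has basis $1,y,\dots,y^{*(r-1)}$, and
\[
\Ext_{C''}(M,K)\cong\Eb(C').
\]
The subspace $C'_+*y$ lies in $C(y^2)=C'\oplus y*C'$ and is concentrated in weights greater than $m$. It is therefore contained in $C'_+\oplus y*C'_+$. Hence right multiplication by $y$ induces a $C''$-linear map $M\langle m\rangle\to M$. Its $r$-th iterate vanishes for reasons of weight. We obtain an exact sequence
\[
\cdots\to M\langle rm+m\rangle\xrightarrow{\ y\ }M\langle rm\rangle\xrightarrow{y^{*(r-1)}}M\langle m\rangle\xrightarrow{\ y\ }M\to\kk\to0.
\]
Applying $\Ext_{C''}(-,K)$ gives a spectral sequence converging to $\Eb(C'')$. The Poincar\'e series of its first page is the right-hand side of the first inequality.

If $y$ is exceptional, then $0\to\kk\langle1\rangle\to M\to\kk\to0$ is classified by some $\xi\in E^{1,1}(C'')$. Its long exact sequence embeds $\Eb(C'')/\Eb(C'')\xi$ in $\Eb(C')$. Now filter $\Eb(C'')$ by the subspaces $\Eb(C'')\xi^b$. The $b$-th graded piece is a quotient of $\Eb(C'')/\Eb(C'')\xi$ shifted by $(b,b)$, and $\Eb(C'')\xi^\nu=0$ by Proposition \ref{prop: nilpotence}.
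\end{proof}

\subsection{Proof of Theorem \ref{thm: series}}
By Lemma \ref{lem: lyndon}(i), a word $w$ satisfies $y\leqslant w<y^{r(y)}$, for $y=\lambda^e\in Y$, exactly when its first Lyndon factor is $\lambda$ and has multiplicity in $[e,r(y)e)$. Thus these intervals partition the non-empty words, and each word in the interval of $y$ has length at least $|y|$.

Fix $n\geqslant1$, and let $y_1<\dots<y_k$ be the elements of $Y$ of length at most $n$. In weights at most $n$ we then have
\[
\kk=C(y_1),\qquad C\big(y_b^{r(y_b)}\big)=C(y_{b+1})\quad(b<k),\qquad C\big(y_k^{r(y_k)}\big)=\A.
\]
By \eqref{eq: les} and the cobar complex, $P_C$ modulo $t^{n+1}$ depends only on $C$ in weights at most $n$. Start from $P_\kk=1+z^{2N-1}t^{2N}$ and apply Proposition \ref{prop: step} to $y_1,\dots,y_k$ in turn, using the second inequality for the exceptional words. There are at most $N$ of those. As $n$ is arbitrary, this proves the theorem over $\F_\ell$, with
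\[
Q=(1+z^{2N-1}t^{2N})\big(1+zt+\dots+(zt)^{\nu-1}\big)^N.
\]

Formula \eqref{eq: product} and the class $U$ are defined over $\Z$. In each weight, the cone of multiplication by $U$ on the integral cobar complex is a finite complex of finitely generated free abelian groups. Its Betti numbers over $\kk$ are the coefficients of $P_\A$. By the universal coefficient theorem, they are no larger in characteristic zero than over $\F_\ell$. \qed

\section{Building the detector}\label{sec: detector}

Here $\kk=\CC$ and $G=D_\ell$ is the dihedral group of order $2\ell$. We identify $c$ with $\Z/\ell$, so that conjugation by $a$ is $b\mapsto2a-b$. Fix a primitive $\ell$-th root of unity $\zeta$, and define $\theta_\pm\in\A_1$ by $\theta_\pm(a)=\zeta^{\pm a}$. Let $\Gamma\subset\A$ be the subalgebra they generate. In this section all products and powers are taken in $\A$.

\begin{prop}\label{prop: detector}
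\leavevmode
\begin{enumerate}[(i)]
\item $\Gamma$ is admissible, and $\Gamma\cong\CC[\theta_+,\theta_-]/(\theta_+\theta_-,\ \theta_+^\ell-\theta_-^\ell)$.
\item $\Eb^{2k,\ell k}(\Gamma)\neq0$ for every $k\geqslant0$.
\end{enumerate}
\end{prop}

The presentation in (i) is a case of Bazlov's theorem \cite{Baz06}. We verify it directly in our conventions.

\begin{proof}
(i) We have $\partial_a\theta_\pm=\zeta^{\pm a}$ and $\alpha_a\theta_\pm=-\zeta^{\pm2a}\theta_\mp$, so $\Gamma$ is admissible by \eqref{eq: leibniz}. By \eqref{eq: product},
\[
(\theta_+\theta_-)(a,b)=\zeta^{a}\zeta^{-b}-\zeta^{b}\zeta^{-(2b-a)}=0,
\]
and likewise $\theta_-\theta_+=0$. Hence for $m\geqslant2$ only the two extreme terms of the Leibniz rule survive, and
\[
\partial_a\theta_+^m=\zeta^a\big(\theta_+^{m-1}+(-\zeta^{2a})^{m-1}\theta_-^{m-1}\big),\qquad
\partial_a\theta_-^m=(-1)^{m-1}\zeta^{-2am}\,\partial_a\theta_+^m.
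\]
An element of positive weight vanishes if and only if it is killed by all the $\partial_a$. Suppose that $\theta_+^{m-1}$ and $\theta_-^{m-1}$ are linearly independent, as they are for $m=2$. Then $\partial_a\theta_+^m\neq0$ for all $a$, and for scalars $x_\pm$
\[
x_+\theta_+^m+x_-\theta_-^m=0\iff x_+=(-1)^m\zeta^{-2am}x_-\ \text{ for all }a.
\]
By induction, $\theta_+^m$ and $\theta_-^m$ are independent for $1\leqslant m<\ell$, and $\theta_+^\ell=\theta_-^\ell\neq0$. So the stated algebra, which has dimension $2\ell$, maps isomorphically onto $\Gamma$.

(ii) By (i), $\Gamma$ is a complete intersection with two generators of weight $1$ and relations of weights $2$ and $\ell$. Tate's resolution \cite{Tat57} gives
\[
\sum_{j,n}\dim E^{j,n}(\Gamma)\,z^jt^n=\frac{(1+zt)^2}{(1-z^2t^2)(1-z^2t^\ell)}.
\]
Thus $E^{2k,\ell k}(\Gamma)\neq0$, and $E^{j,n}(\Gamma)=0$ whenever $2n>\ell j$. In particular $E^{2k-2N,\ell k-2N}(\Gamma)=0$, so \eqref{eq: les} embeds $E^{2k,\ell k}(\Gamma)$ in $\Eb^{2k,\ell k}(\Gamma)$.
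\end{proof}

\section{Applications to Hurwitz spaces}\label{sec: applications}

\subsection{The stable range}\label{sec: range}

\begin{thm}\label{thm: vanishing}
Let $\kk$ be $\F_\ell$ or a field of characteristic zero. There is a constant $\kappa_0\geqslant0$ such that $\Eb^{j,n}(\A)=0$ for $j>\frac2\mu n+\kappa_0$. Consequently
\[
U\colon H_i(\Hur_{n-2N};\kk)\to H_i(\Hur_n;\kk)
\]
is an isomorphism for $i<(1-\frac2\mu)n-\kappa_0-1$.
\end{thm}

\begin{proof}
In Theorem \ref{thm: series}, each monomial $z^2t^{r(y)|y|}$ has exponents satisfying $j\leqslant\frac2\mu n$. So does each $zt^{|y|}$ with $|y|\geqslant3$, as $\mu\leqslant6$. The finitely many remaining numerators, together with $Q$, form a polynomial; let $\kappa_0$ be its degree in $z$. The second statement follows from \eqref{eq: les hur}.
\end{proof}

Write $b_i(n)=\dim H_i(\Hur_n;\Q)$.

\begin{proof}[Proof of Theorem \ref{thm: stab}]
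Take $\kappa=\kappa_0+1$. For $i<(1-\frac2\mu)n-\kappa$, Theorem \ref{thm: vanishing} gives $b_i(n)=b_i(n+2Nk)$ for all $k\geqslant0$. Taking $k$ large and using Theorem \ref{thm: LL}, we find that $b_i(n)=0$ if $i\geqslant2$, and that $b_1(n)=b_0(n)$ if $i=1$. Each component $Z$ is a finite covering of $\Conf_n$, so $H_i(Z;\Q)\to H_i(\Conf_n;\Q)$ is onto. By the dimension count it is an isomorphism.
\end{proof}

\subsection{Detecting unstable classes}\label{sec: classes}
We do not lift the periodicity of $\Gamma$ to a self-map of the cofibre, as is done for $A(1)$ in \cite{Wan26}. Base change alone is enough to produce the classes.

\begin{prop}\label{prop: detect}
Let $G=D_\ell$ and $\kk=\CC$. For every $k\geqslant0$ there is an $n_k\leqslant\ell k$ with $\Eb^{2k,n_k}(\A)\neq0$.
\end{prop}

\begin{proof}
Put $M=\A\otimes_\Gamma\CC$. By Propositions \ref{prop: admissible}(i) and \ref{prop: detector},
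\[
\Ext_\A^{2k,\ell k}(M,K)\cong\Eb^{2k,\ell k}(\Gamma)\neq0.
\]
The submodule $M_{>\ell k}$ has a free resolution generated in weights greater than $\ell k$, so $\Ext_\A^{*,\ell k}(M_{>\ell k},K)=0$. The quotient $M/M_{>\ell k}$ has a finite filtration by trivial modules $\CC\langle m\rangle$ with $m\geqslant0$. For one of them the group $\Ext_\A^{2k,\ell k}(\CC\langle m\rangle,K)=\Eb^{2k,\ell k-m}(\A)$ must be non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: classes}]
Suppose first that $G=D_\ell$. Theorem \ref{thm: vanishing} forces $n_k\geqslant\mu k-\mu\kappa_0/2$. By \eqref{eq: les hur}, one of the groups
\[
H_{n_k-2k}(\Hur_{n_k};\Q),\qquad H_{n_k-2k-1}(\Hur_{n_k-2\ell};\Q)
\]
is non-zero, and for large $k$ its degree is at least $2$. A tuple which does not generate $D_\ell$ is constant, and its component is a copy of the configuration space. So the non-zero group comes from connected covers.

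For general $G$, let $H$ be the Sylow $\ell$-subgroup and $\Phi$ its Frattini subgroup. An involution acts non-trivially on the $\F_\ell$-vector space $H/\Phi$, since otherwise $G/\Phi$ would not be generated by involutions. Projecting to a line on which it acts by $-1$ gives a surjection $G\to D_\ell$, which maps $c$ onto the set of reflections. We obtain a finite covering of a union of components of $\CHur_n^{D_\ell}$ by $\CHur_n^G$. By transfer, it remains to show that every component is hit when $n$ is large.

Take a generating tuple of $n>2N\ell^2$ reflections, where $N=|c|$ refers to $G$. Some reflection $a$ occurs more than $2N\ell$ times. By \eqref{eq: relations}, the component of the tuple is $u_a^{N\ell}x$, where $x$ is the component of a tuple that still contains $a$ and hence generates $D_\ell$. The second relation in \eqref{eq: relations} lets us conjugate the index of any factor $u_b$ by any entry of this tuple. So the component equals $(\prod_bu_b^N)\,x$, with $b$ ranging over all reflections. A tuple of this form lifts to one in which every element of $c$ occurs, and such a lift generates $G$.
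\end{proof}

\begin{rem}\label{rem: gap}
For $\ell\geqslant7$, the only denominators in Theorem \ref{thm: series} with $r(y)|y|<\ell$ come from Lyndon words of height $2$ and odd length between $3$ and $\ell/2$. An analogue of Proposition \ref{prop: nilpotence} for the extension classes of these words would give stability of slope $1-\frac2\ell$. In view of Hough's conjecture we expect this to be the true slope, but we have not proved it.
\end{rem}

\section{Consequences for class groups}\label{sec: arithmetic}

Theorem \ref{thm: series} bounds the size of the unstable homology as well as its position. This is the source of the explicit condition on $q$ in Theorem \ref{thm: moments}.

\begin{prop}\label{prop: betti}
Let $q$ and $\rho$ be real numbers with $\max(N,q^{1/\mu})<\rho<q^{1/2}$. Then
\[
\sum_{i\geqslant2}b_i(n)\,q^{(n-i)/2}=O(\rho^n).
\]
\end{prop}

\begin{proof}
Work over $\Q$. The product in Theorem \ref{thm: series} converges at $(z,t)=(q^{1/2},\rho^{-1})$, because $z^2t^{r(y)|y|}\leqslant q\rho^{-\mu}<1$ and $\sum_yt^{|y|}\leqslant\sum_m(N/\rho)^m<\infty$. Hence there is a constant $B$ such that, for all $n$,
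\[
\sum_j\dim\Eb^{j,n}(\A)\,q^{j/2}\leqslant B\rho^n.
\]
For $i\geqslant2$, Theorem \ref{thm: LL} gives $b_i(n+2Nk)=0$ for large $k$. So $b_i(n)$ is at most the sum of the dimensions of the kernels of the successive maps $U$, and \eqref{eq: les hur} gives
\[
b_i(n)\leqslant\sum_{k\geqslant1}\dim\Eb^{\,n+2Nk-i-1,\ n+2Nk}(\A).
\]
Multiplying by $q^{(n-i)/2}$ and summing over $i$, we get at most $Bq^{1/2}\rho^n\sum_{k\geqslant1}(\rho q^{-1/2})^{2Nk}$, which is $O(\rho^n)$.
\end{proof}

Now let $H$ and $q$ be as in Theorem \ref{thm: moments}, and let $G=H\rtimes\Z/2$, so that $N=|H|$. We quote the following from \cite[\S7, and the proof of Theorem 8.8]{EVW16}. For odd $n\geqslant3$ there is a finite \'etale cover $\mathcal X_n$ of $\Conf_n$ over $\F_q$ with these properties.
\begin{enumerate}[(a)]
\item The average in Theorem \ref{thm: moments} equals $|\mathcal X_n(\F_q)|/(q^n-q^{n-1})$.
\item For a suitable auxiliary prime $p'$, the dimension of $H^i(\mathcal X_{n,\overline\F_q};\Q_{p'})$ is at most that of $H^i(\CHur_n/G;\Q)$, with equality for $i=0$.
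\item For large $n$, exactly one geometric component of $\mathcal X_n$ is defined over $\F_q$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm: moments}]
Let $n$ be large, and apply the Grothendieck--Lefschetz trace formula and Poincar\'e duality to the smooth $n$-dimensional variety $\mathcal X_n$. By (b) and Theorem \ref{thm: stab}, the cohomology of each geometric component in degrees $0$ and $1$ is pulled back from $\Conf_n$. By (c), these two degrees contribute $|\Conf_n(\F_q)|=q^n-q^{n-1}$. By (b) and Deligne's bounds \cite{Del80}, each degree $i\geqslant2$ contributes at most $b_i(n)q^{n-i/2}$ in absolute value.

Since $q>|H|^2$, we have $\delta<\frac12$, and we may assume $\delta+\varepsilon<\frac12$. Proposition \ref{prop: betti} with $\rho=q^{\delta+\varepsilon}$ gives
\[
|\mathcal X_n(\F_q)|=q^n-q^{n-1}+O\big(q^{(\frac12+\delta+\varepsilon)n}\big),
\]
and the theorem follows from (a).
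\end{proof}

\end{document}
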